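# Minimizing Branching Programs and Formulas from Total Truth Tables is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glinskih and Riazanov proved that minimizing a branching program for a *partial* truth table of length $N$ takes time $N^{\Omega(\log\log N)}$ under the Exponential Time Hypothesis. We prove that the problem is NP-hard under randomized polynomial-time many-one reductions, even for *total* truth tables, and even to approximate within some constant factor greater than 1. The same reduction gives NP-hardness for read-$k$ branching programs for every $k\ge2$, and for the Minimum Formula Size Problem. For partial truth tables, branching program size is NP-hard to approximate within every constant factor.

## 1. Introduction

A *branching program* (BP) is a directed acyclic graph with a source and two sinks, labelled 0 and 1. Each non-sink node queries a variable and has an outgoing 0-edge and an outgoing 1-edge. Its size is its number of nodes. It is *read-$k$* if every path queries each variable at most $k$ times. An *OBDD* is a read-once BP whose paths all respect one variable order.

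A *formula* is a binary tree with arbitrary binary gates and with literals or constants at the leaves. Its size is its number of leaves. A *De Morgan formula* uses only the gates $\wedge$ and $\vee$.

The problem MBPSP takes the truth table of $F:\{0,1\}^n\to\{0,1\}$, of length $N=2^n$, and an integer $s$. It asks whether $F$ has a BP of size at most $s$. In the partial version MBPSP\*, the table may contain don't-care entries. MFSP and MCSP are the analogous problems for De Morgan formulas and for circuits.

### Previous results

* **Branching programs.** Glinskih and Riazanov [GR] proved that MBPSP\* requires deterministic time $N^{\Omega(\log\log N)}$ under the Exponential Time Hypothesis (ETH). They proved the same for the partial problems for OBDDs and read-$k$ programs. Their instances can be solved in time $N^{O(\log\log N)}$. They asked for NP-hardness, for hardness of the total problem, and for stronger time lower bounds. Total OBDD minimization is in P [FS].
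* **Formulas.** Ilango [Ila21] proved that total MFSP is not in P under ETH. NP-hardness for total functions was known for bounded-depth models: DNFs [Mas], OR-AND-MOD circuits [HOS], and constant-depth formulas, the last under randomized quasipolynomial-time reductions [Ila20].
* **Circuits.** Hirahara [Hir] proved that partial MCSP and several related problems are NP-hard under randomized reductions. His proof uses Uhlig's mass-production theorem, which [GR] identify as the obstacle to adapting it to BPs. For total MCSP, NP-hardness is known with a random oracle [Ila23] or under unproven assumptions [HI].
* **Cryptographic hardness.** BP size and formula size are hard to approximate if factoring Blum integers is hard [AKRR].

Two manuscripts of October 2026 report refutations of ETH (see [MIT]), which would make the ETH-based statements above vacuous. Nothing below depends on the status of ETH.

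### New results

**Theorem 1 (total functions).** There are a constant $\varepsilon>0$ and a randomized polynomial-time algorithm that maps a SAT instance $\Psi$ to the truth table of a total Boolean function $F$ and integers $s,s'$, with the following properties.

1. If $\Psi$ is satisfiable, then $F$ always has a read-twice BP of size at most $s$ and a De Morgan formula of size at most $s'$.
2. If $\Psi$ is unsatisfiable, then with probability at least $1-2^{-|\Psi|}$, every BP for $F$ has size greater than $(1+\varepsilon)s$ and every formula for $F$ has size greater than $(1+\varepsilon)s'$.

**Theorem 2 (partial functions).** For every constant $\gamma\ge1$ there is a randomized polynomial-time algorithm that maps a SAT instance $\Psi$ to the truth table of a partial function $f$ and an integer $s$, with the following properties.

1. If $\Psi$ is satisfiable, then some OBDD of size at most $s$ always agrees with $f$.
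2. If $\Psi$ is unsatisfiable, then with probability at least $1-2^{-|\Psi|}$, no BP of size at most $\gamma s$ agrees with $f$.

Thus the following problems are NP-hard under randomized many-one reductions with one-sided error:

* MBPSP, and its read-$k$ version for each $k\ge2$;
* MFSP, and its version over the full binary basis;
* the partial minimization problem for every class of BPs that contains the OBDDs.

If any of them is in P, then $\mathrm{NP}\subseteq\mathrm{coRP}$, and so $\mathrm{NP}=\mathrm{ZPP}$. If any is in BPP, then $\mathrm{NP}\subseteq\mathrm{BPP}$. If SAT requires randomized time $2^{|\Psi|^{\Omega(1)}}$, then each requires randomized time $2^{N^{\Omega(1)}}$.

To our knowledge, NP-hardness was open for each of MBPSP\*, MBPSP and MFSP. Our reductions are randomized, like that of [Hir] and unlike that of [GR]. We do not prove hardness under deterministic reductions.

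### Proof idea

We reduce from hypergraph vertex cover. Following Hirahara [Hir], we give each vertex a random key. For each edge we encrypt a secret bit so that the key of any vertex of the edge decrypts it. We repeat this for a constant number $T$ of rounds with the same keys. Decrypting all rounds requires about as many bits of storage as the keys of a vertex cover.

A total function must also specify which ciphertexts are valid, and that information could help with decryption. To prevent this, we give each round $t$ its own block of variables $y_t$, and add one shared block $x$. When only $y_t$ is nonzero, $F$ recognizes the ciphertexts of round $t$. When in addition $x=y_t$, it reveals their secrets.

In the spirit of Nechiporuk [Nec], we split the description of a BP or formula among the blocks. The part belonging to a block is not needed when that block is zero. The part belonging to $y_t$ must store the ciphertexts of round $t$, and it cannot help in any other round. So the cost of a cover is paid on top of the cost of all the ciphertexts. Constructions in the style of Lupanov [Lup] match this lower bound up to a factor arbitrarily close to 1, so the approximation gap survives.

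All logarithms are base 2.

## 2. The source problem

A hypergraph, possibly with repeated edges, is *$d$-bounded* if each edge has between 1 and $d$ vertices and each vertex lies in at most $d$ edges. A *cover* is a set of vertices that meets every edge. Let $\tau(H)$ be the minimum size of a cover of $H$.

The only external result we use is the standard hardness of Label Cover [AS, ALMSS, Raz, Fei]:

> For every $\varepsilon_0>0$ there are a finite set $\Sigma$ and an integer $D_0$ for which the following is NP-hard. The input is a $D_0$-regular bipartite graph with a map $\pi_{uv}:\Sigma\to\Sigma$ on each edge $(u,v)$. A labelling $A$ satisfies $(u,v)$ if $\pi_{uv}(A(u))=A(v)$. The task is to distinguish instances where some labelling satisfies all edges from those where every labelling satisfies at most an $\varepsilon_0$ fraction.

The usual construction gives a biregular graph of constant degrees. To make it regular, replace each vertex of degree $j$ by $j$ copies and join all copies of adjacent vertices. This preserves the optimum.

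The next lemma is a form of the Lund–Yannakakis reduction [LY].

**Lemma 3.** For every $\gamma\ge1$ there is a power of two $d$ such that the following is NP-hard. Given a $d$-bounded hypergraph $H$ on $\nu$ vertices and an integer $k$ with $\nu/d\le k\le\nu$, distinguish $\tau(H)\le k$ from $\tau(H)>\gamma k$.

*Proof.* Take a Label Cover instance with $\varepsilon_0=1/(2\gamma^2)$, and let $k$ be its number of vertices. The vertices of $H$ are the pairs (vertex, label), so $\nu=k|\Sigma|$. For every edge $(u,v)$ and every $Z\subseteq\Sigma$, include the nonempty hyperedge
$$\{(u,\alpha):\pi_{uv}(\alpha)\in Z\}\ \cup\ \{(v,\beta):\beta\notin Z\}.$$
Let $d$ be a power of two that is at least $\max(2|\Sigma|,D_02^{|\Sigma|})$. Then $H$ is $d$-bounded. A labelling that satisfies all edges gives a cover of size $k$.

Conversely, let $Q$ be a cover with $|Q|\le\gamma k$, and put $Q_u=\{\alpha:(u,\alpha)\in Q\}$. For each edge $(u,v)$, the hyperedge with $Z=Q_v$ shows that some $\alpha\in Q_u$ has $\pi_{uv}(\alpha)\in Q_v$. Label each vertex $u$ by a random element of $Q_u$. The edge $(u,v)$ is then satisfied with probability at least
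$$\frac1{|Q_u||Q_v|}\ge\frac4{(|Q_u|+|Q_v|)^2}.$$
By regularity, the average of $|Q_u|+|Q_v|$ over edges is at most $2\gamma$. By convexity, some labelling satisfies at least a $1/\gamma^2>\varepsilon_0$ fraction of the edges. ∎

By taking disjoint copies, we may assume that $\nu\ge|\Psi|$ and that $\nu$ exceeds any given constant.

## 3. An encryption experiment

Given $d$, fix the following constants:

* $\delta=1/(10d)$;
* an integer $h>2d$ with $1+2^{2d-h}\le2^\delta$;
* a power of two $\lambda\ge h/\delta$;
* $\kappa=d\lambda$ and $T=\lambda/\delta$.

Let $\Gamma$ be a $d$-bounded hypergraph with $M$ vertices. Order the vertices within each edge. At each vertex $v$, give the edges $e\ni v$ distinct numbers $j(v,e)\in[d]$.

**Keys.** Each vertex receives an independent uniform key
$$K_v=(\xi_v,\zeta_v)\in\mathbb F_2^{\lambda-d}\times\mathbb F_2^d .$$

**One round.** For every incidence $v\in e$, choose an independent uniform *seed* $r_{v,e}\in\mathbb F_2^{\lambda-d}$. Define the *pad*
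$$p_{v,e}=\langle r_{v,e},\xi_v\rangle+(\zeta_v)_{j(v,e)}\in\mathbb F_2 .$$
Let $v_1$ be the first vertex of $e$. The *secret* of $e$ is $B(e)=p_{v_1,e}$. The *ciphertext* $C(e)\in\{0,1\}^\kappa$ consists of:

* the seeds $r_{v,e}$ for $v\in e$;
* the differences $p_{v,e}+p_{v_1,e}$ for $v\in e\setminus\{v_1\}$;
* independent uniform filler bits that bring the length up to $\kappa$.

Perform $T$ rounds with the same keys and with independent seeds and fillers. Let $C_t$ and $B_t$ be the lists of all ciphertexts and all secrets of round $t$. The length of $C_t$ is
$$W=\kappa|E(\Gamma)|\le d^2\lambda M .$$

The experiment has two basic properties.

**(Decryption)** For any $v\in e$, the secret $B(e)$ is determined by $C(e)$ and $K_v$. Compute $p_{v,e}$ and, if $v\ne v_1$, add the corresponding difference.

**(Uniformity)** Each single $C_t$ is uniform on $\{0,1\}^W$. Indeed, conditioned on the seeds, the fillers and all $\xi_v$, the bits of the $\zeta_v$ make the pads of that round independent and uniform.

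### 3.1 Guessing all the secrets

The following proof combines the passage to a blockwise-dense distribution [GLMWZ, CDGS] with the collision argument of the leftover hash lemma [ILL].

**Lemma 4.** For any fixed functions $D_1,\dots,D_T$,
$$\Pr[D_t(C_t)=B_t\text{ for all }t]\le2^{\,1-\lambda(\tau(\Gamma)-4\delta M)}.$$

*Proof.* Let $K$ be the list of keys and put $q_t(K)=\Pr[D_t(C_t)=B_t\mid K]$. The rounds are independent given $K$. By the AM–GM inequality, the probability in question is
$$\mathbb E\prod_tq_t(K)\le\frac1T\sum_t\mathbb E\,q_t(K)^T .$$
Fix $t$ and write $D=D_t$ and $q=q_t$. Let $\mu$ be the uniform measure on key lists, and put
$$A=\{K:q(K)>2^{-\delta M}\}.$$
Then $\mathbb E\,q(K)^T\le\mu(A)+2^{-\lambda M}$. Since $\tau(\Gamma)\le M$, it suffices to prove
$$\mu(A)\le2^{-\lambda(\tau(\Gamma)-4\delta M)}.\tag{1}$$
We may assume that $A$ is nonempty.

*Step 1: fix some keys.* Choose an inclusion-maximal vertex set $J$ for which some value $\alpha$ satisfies
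$$\Pr_{K\in A}[K_J=\alpha]\ge2^{-h|J|}.$$
The empty set qualifies, so $J$ exists. Put $A'=\{K\in A:K_J=\alpha\}$, and let $I$ be the complement of $J$. Since $2^{-h|J|}\mu(A)\le\mu(A')\le2^{-\lambda|J|}$, we have
$$\mu(A)\le2^{-(\lambda-h)|J|}.\tag{2}$$
By maximality, $\Pr_{K\in A'}[K_S=\beta]\le2^{-h|S|}$ for every $S\subseteq I$ and every $\beta$. Summing over the values of $\zeta_S$, each value of $\xi_S$ has probability at most $2^{(d-h)|S|}$. So for independent uniform $K,K'\in A'$,
$$\Pr[\xi_S=\xi'_S]\le2^{(d-h)|S|}\qquad\text{for all }S\subseteq I.\tag{3}$$

*Step 2: bound the collision probability of the remaining pads.* Let $R$ denote the seeds and fillers of one round. Let $p(R,K)\in\mathbb F_2^{n_I}$ be the list of pads at the vertices of $I$, where $n_I=\sum_{v\in I}\deg v$. Define
$$\operatorname{col}(R)=\Pr_{K,K'\in A'}[p(R,K)=p(R,K')].$$
If $\xi_v\ne\xi'_v$, then all pads at $v$ agree with probability exactly $2^{-\deg v}$ over $R$. In every case this probability is at most $2^{-\deg v}(1+2^d\,\mathbf 1[\xi_v=\xi'_v])$. Seeds at different vertices are independent. Expanding the product over $v\in I$ and using (3) gives
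$$\mathbb E_R\operatorname{col}(R)\le2^{-n_I}\sum_{S\subseteq I}2^{(2d-h)|S|}=2^{-n_I}(1+2^{2d-h})^{|I|}\le2^{-n_I+\delta M}.\tag{4}$$

*Step 3: show that $J$ is nearly a cover.* Let $u$ be the number of edges contained in $I$. Fix $R$. The pads at $J$ are the same for all $K\in A'$, so the ciphertexts and secrets are functions of the pad vector $p\in\mathbb F_2^{n_I}$. Let $G_R$ be the set of vectors $p$ for which $D$ outputs all secrets correctly.

Flipping all pads of an edge contained in $I$ preserves every ciphertext and flips the secret of that edge. These flips partition $\mathbb F_2^{n_I}$ into orbits of size $2^u$, and $G_R$ contains at most one point of each orbit. Hence $|G_R|\le2^{n_I-u}$.

By the definition of $A$, Jensen's inequality, Cauchy–Schwarz and (4),
$$2^{-2\delta M}<\Big(\mathbb E_R\Pr_{K\in A'}[p(R,K)\in G_R]\Big)^2\le\mathbb E_R\big[|G_R|\operatorname{col}(R)\big]\le2^{-u+\delta M}.$$
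So $u<3\delta M$. Adding to $J$ one vertex from each of these $u$ edges gives a cover. Therefore $|J|\ge\tau(\Gamma)-3\delta M$.

Finally, $h\le\delta\lambda$ gives
$$(\lambda-h)|J|\ge\lambda|J|-\delta\lambda M\ge\lambda(\tau(\Gamma)-4\delta M).$$
Together with (2), this proves (1). ∎

### 3.2 The costs of ciphertexts and keys add

Put $g=\lfloor\delta\lambda M/(2T+2)\rfloor$, so that $g=\Omega(M)$. Fix arbitrary functions $\varphi_t,\psi_t$ on binary strings, for $t\in[T]$. They may depend on $\Gamma$ but not on the randomness of the experiment.

A *description* of an outcome is a tuple of strings $(\sigma,U,P_1,\dots,P_T)$ with $|\sigma|=g$ such that
$$\varphi_t(\sigma,P_t)=C_t\quad\text{and}\quad\psi_t(\sigma,U,P_t)=B_t\qquad\text{for all }t.$$
Its *cost* is $|U|+\sum_t|P_t|$. Note that $\varphi_t$ does not see $U$.

**Lemma 5.** With probability $1-2^{-\Omega(M)}$, the outcome has no description of cost at most
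$$\Lambda=TW+\lambda(\tau(\Gamma)-5\delta M).$$

*Proof.* Fix lengths $|U|=m_0$ and $|P_t|=m_t$ with sum at most $\Lambda$. Since $\Lambda=O(M)$ and $T$ is constant, there are $M^{O(1)}$ choices of lengths. It suffices to show that a description with the chosen lengths exists with probability at most $(T+2)2^{-g}$.

Put $\Delta_t=m_t-W+2g$. Call $c\in\{0,1\}^W$ *$t$-heavy* if, for some $\sigma\in\{0,1\}^g$, more than $2^{\Delta_t}$ strings $P\in\{0,1\}^{m_t}$ satisfy $\varphi_t(\sigma,P)=c$. Each $\sigma$ accounts for at most $2^{m_t-\Delta_t}=2^{W-2g}$ heavy strings. By Uniformity, the probability that some $C_t$ is $t$-heavy is at most $T2^{-g}$.

Now consider outcomes that have a description with these lengths and in which no $C_t$ is $t$-heavy. Such outcomes exist only if every $\Delta_t\ge0$. For each $\sigma$, each $U$, and each choice of indices $i_t\in[2^{\Delta_t}]$, define functions $D_1,\dots,D_T$ as follows. On input $c$, the function $D_t$ finds the lexicographically $i_t$-th string $P\in\{0,1\}^{m_t}$ with $\varphi_t(\sigma,P)=c$, and outputs $\psi_t(\sigma,U,P)$. If there is no such string, it outputs a default value.

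For each outcome under consideration, one of these tuples satisfies $D_t(C_t)=B_t$ for all $t$. The number of tuples is at most
$$2^{\,g+m_0+\sum_t\Delta_t}\le2^{(2T+1)g+\lambda(\tau(\Gamma)-5\delta M)}.$$
By Lemma 4 and a union bound, these outcomes have total probability at most
$$2^{\,1+(2T+1)g-\delta\lambda M}\le2^{1-g}.\qquad∎$$

## 4. The functions $F$ and $f$

Let $H=(V,E)$ and $k$ be an instance from Lemma 3, with $|V|=\nu$. Let $\eta\in(0,1/2]$ be a constant, to be chosen in Section 7 after the constants of Section 3. From now on, asymptotic notation refers to $\nu\to\infty$ with all these constants fixed.

Let $\ell$ be the least power of two with $\ell\ge(\log\nu)/\eta$, and put $L=2^\ell$. Then $\ell=\Theta(\log\nu)$ and $\nu\le L\le\nu^{2/\eta}$.

Let $\Gamma$ consist of $L$ disjoint copies of $H$. Its vertices are $(v,a)$ and its edges are $(e,a)$, for $a\in\{0,1\}^\ell$. Use the same vertex orders and edge numbers in every copy. We have
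$$M=\nu L,\qquad\tau(\Gamma)=L\tau(H),\qquad W=\kappa|E|L,\qquad 5\delta M=\frac M{2d}\le\frac{kL}2.\tag{5}$$
Run the experiment of Section 3 on $\Gamma$.

Identify the edges of $H$ with distinct *nonzero* strings of length $\lceil\log(|E|+1)\rceil$. Each edge meets at most $d(d-1)$ others. So we can greedily choose colours $\chi(e)\in\{0,1\}^{2\log d}$ such that intersecting edges have different colours.

A *block* of variables has three fields, in this order:

* a *name* of $\lceil\log(|E|+1)\rceil$ bits;
* an *address* of $\ell$ bits;
* a *tail* of $w=2\log d+\kappa$ bits.

For large $\nu$, the block length $b$ is at most $2\ell$. Define the *records*
$$\rho_t(e,a)=\big(e,\ a,\ (\chi(e),C_t(e,a))\big)\in\{0,1\}^b\setminus\{0\}.$$

**The total function.** $F$ has $T+1$ blocks $x,y_1,\dots,y_T$. It equals 1 exactly when there are $t,e,a$ such that

* $y_t=\rho_t(e,a)$, and $y_{t'}=0$ for all $t'\ne t$; and
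* either $x=0$, or both $x=y_t$ and $B_t(e,a)=1$.

**The partial function.** $f$ has one block. Set $f(\rho_t(e,a))=B_t(e,a)$ for all $t,e,a$, and leave $f$ undefined elsewhere. By Decryption, equal records have equal secrets, so $f$ is well defined.

Both functions have $O(\log\nu)$ variables. Their truth tables can be generated in randomized polynomial time.

## 5. Small programs from a small cover

A *table function* is a function
$$G(a,z)=\Phi(\theta(a),z),\qquad a\in\{0,1\}^\ell,\ z\in\{0,1\}^w,$$
where $\theta:\{0,1\}^\ell\to\{0,1\}^j$ for some $j\in\{\lambda,\kappa\}$, and $\Phi:\{0,1\}^{j+w}\to\{0,1\}$. Its *weight* is $jL$, the number of bits in the table $\theta$. There are only constantly many choices of $j$ and $\Phi$.

The next lemma adapts the classical constructions for arbitrary Boolean functions; see [Weg] for BPs and [Lup] for formulas. We need the leading constant 1, so we give the proofs.

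**Lemma 6.**

(a) Any family of table functions of total weight $S$ is computed by an OBDD with one root per function, with variable order $a,z$, and with at most $S/\ell+O(\ell L)$ nodes.

(b) A table function of weight $jL$ has a De Morgan formula of size at most $(1+o(1))\,jL/\log\ell$. The $o(1)$ term is uniform over table functions.

*Proof.* (a) Both $j$ and $\ell$ are powers of two, and $j<\ell$ for large $\nu$. For each function, read all but the last $\log(\ell/j)$ address bits with a complete decision tree. This takes fewer than $jL/\ell$ query nodes.

The subfunction remaining at a leaf is determined by $j$, $\Phi$ and $\ell/j$ table entries, which together hold $\ell$ bits. Hence only $O(2^\ell)=O(L)$ subfunctions can occur in the whole family. Each has an ordered decision tree with $O(\ell)$ nodes. Build each of these trees once, and direct the edges leaving the first trees to the appropriate roots.

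(b) Put $m=\ell/2$ and write $a=(\alpha,\beta,\alpha')$, with $|\alpha|=m$ and $|\beta|=2\log\ell$.

Index the coordinates of $\alpha$ by the vectors $i\in\mathbb F_2^{\log m}$. Call $o\in\{0,1\}^m$ a *centre* if $\sum_io_i\,i=0$. Let $o^{(i)}$ be $o$ with coordinate $i$ flipped. Every $\alpha$ equals $o^{(i)}$ for exactly one centre $o$ and one index $i$, namely $i=\sum_{i'}\alpha_{i'}\,i'$. So the *spheres* $\{o^{(i)}:i\}$ partition the cube into $2^m/m$ sets. Within the sphere of $o$, the literal $[\alpha_i\ne o_i]$ is true only at $o^{(i)}$.

A *piece* is specified by a sphere for $\alpha$ and a value of $\alpha'$. There are $L/(m\ell^2)$ pieces. Membership in a piece has a formula of size $O(\ell^2)$.

Put $q=\lfloor(\log\ell-3\log\log\ell)/j\rfloor$. Partition the $\ell^2$ values of $\beta$ into $\lceil\ell^2/q\rceil$ *strips* of at most $q$ values each. Fix a piece $(o,\alpha')$. For a strip $Z$ and an index $i$, define the *pattern*
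$$\pi_{Z,i}:Z\to\{0,1\}^j,\qquad\pi_{Z,i}(\beta)=\theta(o^{(i)},\beta,\alpha').$$
On this piece,
$$G=\bigvee_Z\ \bigvee_\pi\ \Big(\bigvee_{i:\,\pi_{Z,i}=\pi}[\alpha_i\ne o_i]\Big)\wedge\big[\beta\in Z\text{ and }\Phi(\pi(\beta),z)=1\big],$$
where $\pi$ ranges over the patterns that occur for $Z$.

For one strip, the first factors contain $m$ literals in total. There are at most $2^{jq}\le\ell/\log^3\ell$ patterns. Each second factor has a DNF of size at most $q2^w(2\log\ell+w)=O(\log^2\ell)$. One strip therefore costs $m+O(\ell/\log\ell)=(1+o(1))m$ leaves.

Including its membership test, one piece costs $(1+o(1))m\ell^2/q$ leaves. The disjunction over all pieces has size $(1+o(1))L/q=(1+o(1))jL/\log\ell$. ∎

Define
$$S_0=\lambda kL,\qquad S_1=TW+S_0.$$
Both are $\Theta(M)$.

**Lemma 7.** Suppose $\tau(H)\le k$. For every outcome of the experiment:

(a) some OBDD of size at most $(1+o(1))S_0/\ell$ agrees with $f$;

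(b) $F$ has a read-twice BP of size at most $(1+o(1))S_1/\ell$;

(c) $F$ has a De Morgan formula of size at most $(1+o(1))S_1/\log\ell$.

*Proof.* Let $Q$ be a cover of $H$ of size at most $k$. For each edge $e$, choose $v(e)\in Q\cap e$. We define three kinds of functions.

*Decryption.* For $v\in Q$, define $\mathrm{Dec}_v(a,z)$ as follows. Parse the tail $z$ as a colour and a ciphertext $c$. If $v$ lies in an edge $e$ of that colour, then $e$ is unique, and we decrypt $c$ as a ciphertext of $(e,a)$ using the key $K_{(v,a)}$. Otherwise we output 0. This is a table function of weight $\lambda L$, with $\theta(a)=K_{(v,a)}$.

For a block $x$ with address $a$ and tail $z$, let $\mathrm{Dec}(x)$ be 1 if the name is zero, $\mathrm{Dec}_{v(e)}(a,z)$ if the name is an edge $e$, and 0 otherwise. Then
$$\mathrm{Dec}(0)=1,\qquad\mathrm{Dec}(\rho_t(e,a))=B_t(e,a).$$
In particular, $\mathrm{Dec}$ agrees with $f$.

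*Checking records.* Let $\mathrm{Check}_t(y)=1$ exactly when $y=\rho_t(e,a)$ for some $e,a$. When the name is fixed to $e$, this becomes $[z=(\chi(e),C_t(e,a))]$, a table function of weight $\kappa L$.

*Checking the form of the input.* Let $\mathrm{Form}=1$ exactly when precisely one $y_t$ is nonzero and $x\in\{0,y_t\}$ for that $t$. Since $T$ is constant, $\mathrm{Form}$ has a De Morgan formula of size $O(b)$. It also has an OBDD of size $O(b)$. This OBDD reads the blocks position by position, remembering which blocks have been nonzero and which have agreed with $x$ so far.

By the definition of $F$,
$$F=\mathrm{Form}\ \wedge\ \Big(\bigvee_t\mathrm{Check}_t(y_t)\Big)\ \wedge\ \mathrm{Dec}(x).\tag{6}$$

To compute $\mathrm{Dec}$ or $\mathrm{Check}_t$ by an OBDD, read the name with a tree of size $O(\nu)$ and continue at the appropriate root from Lemma 6(a). The sizes are at most $S_0/\ell+O(\ell L+\nu)$ and $W/\ell+O(\ell L+\nu)$, respectively. The error terms are $o(M/\ell)$, since $\ell^2=o(\nu)$ and $\ell=o(L)$. This proves (a).

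The conjunction or disjunction of two BPs is obtained by redirecting one sink of the first to the source of the second. Applying this to (6) gives a BP of size at most $(1+o(1))S_1/\ell$. On any path, each variable is read at most once in $\mathrm{Form}$ and at most once afterwards. This proves (b).

For (c), write $\mathrm{Check}_t$ as a disjunction over the edge names, and write
$$\mathrm{Dec}=[\text{name}=0]\vee\bigvee_{v\in Q}\Big(\Big(\bigvee_{e:\,v(e)=v}[\text{name}=e]\Big)\wedge\mathrm{Dec}_v\Big).$$
Each table function now occurs once in (6), and their total weight is at most $S_1$. All other parts have $O(\nu\log\nu)=o(M/\log\ell)$ leaves. Lemma 6(b) gives (c). ∎

## 6. Splitting a program among the blocks

**Lemma 8.** Fix a constant $c_0$ and a set of at most $T+1$ blocks of variables. Consider either of the following classes:

* BPs of size at most $X/\ell$;
* formulas of size at most $X/\log\ell$.

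Here $X\le c_0M$ and $\nu$ is large. Every member of the class can be encoded by a *skeleton* and one string per block, with the following properties.

1. The skeleton has $o(M)$ bits. It is self-delimiting and determines the lengths of the block strings.
2. The block strings have total length at most $(1+2\eta)X$.
3. A fixed rule computes the output on any given input from the skeleton and the strings of only those blocks on which the input is nonzero.

*Proof.* *Branching programs.* Each non-sink node has exactly one outgoing 0-edge, and the graph is acyclic. So the 0-edges form two trees, rooted at the two sinks, which together contain all nodes. Order the children in these trees arbitrarily and number the nodes in preorder. There are $O(M/\ell)\le M$ nodes, so a node number fits in
$$\lceil\log M\rceil\le\ell+\log\nu+1\le(1+2\eta)\ell$$
bits.

The skeleton lists the two trees as balanced parenthesis strings, the variable of each non-sink node, and the number of the source. There are $O(\ell)$ variables, so its length is $O((M/\ell)\log\ell)=o(M)$.

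The string of a block lists, in node order, the numbers of the 1-successors of the nodes that query a variable of that block. This gives property 2. On an input where a block is zero, the computation never follows a 1-edge out of a node of that block. This gives property 3.

*Formulas.* The skeleton records the tree and its gates. For each leaf it records either its constant value, or the sign of its literal and the block of its variable. This takes $O(1)$ bits per leaf, and $O(M/\log\ell)=o(M)$ bits in total.

The string of a block lists, from left to right, the positions within the block of the variables at that block's leaves. Each position takes
$$\lceil\log b\rceil\le\log\ell+1\le(1+2\eta)\log\ell$$
bits. If a block is zero, the values of its leaves are determined by their signs alone. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

Apply Lemma 3 with $\gamma=2$. This fixes $d$ and the constants of Section 3. Put
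$$\omega=\frac1{2(Td^3+1)}.$$
Choose a rational $\eta\in(0,1/2]$ with $(1+\eta)^2(1+2\eta)\le1+\omega$, and set $\varepsilon=\eta$. The reduction outputs $F$ together with
$$s=\lfloor(1+\eta)S_1/\ell\rfloor,\qquad s'=\lfloor(1+\eta)S_1/\log\ell\rfloor .$$

If $\Psi$ is satisfiable, then $\tau(H)\le k$. Lemma 7 gives the required BP and formula, since $\nu$ is large.

Suppose $\Psi$ is unsatisfiable, so that $\tau(H)>2k$. Since $W\le d^2\lambda M\le d^3S_0$, we have $S_1\le(Td^3+1)S_0$. By (5), the threshold of Lemma 5 satisfies
$$\Lambda\ge TW+\tfrac32S_0=S_1+\tfrac12S_0\ge(1+\omega)S_1.\tag{7}$$

We now define functions $\varphi_t,\psi_t$ for Lemma 5, using the evaluation rule for BPs from Lemma 8. They read $\sigma$ as a skeleton padded to length $g$, read $U$ as the string of block $x$, and read $P$ as the string of block $y_t$.

* The function $\varphi_t(\sigma,P)$ evaluates the program on all inputs with $y_t=(e,a,(\chi(e),c))$ and all other blocks zero, including $x$. For each $(e,a)$, it outputs the unique accepted $c$.
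* The function $\psi_t(\sigma,U,P)$ first finds these values $c$ using $\varphi_t$. For each $(e,a)$, it then outputs the value of the program on the input with $x=y_t=(e,a,(\chi(e),c))$ and all other blocks zero.

If a step fails, the functions return a default value. By property 3 of Lemma 8, their arguments suffice for these evaluations. Their definitions depend on $H$ but not on the randomness of the experiment.

Suppose $F$ has a BP of size at most $(1+\varepsilon)s$. Encode it by Lemma 8 with $X=(1+\eta)^2S_1$. The skeleton has length $o(M)\le g$. By the definition of $F$, the function $\varphi_t$ returns $C_t$ on this encoding and $\psi_t$ returns $B_t$. So the encoding is a description of the outcome. By (7), its cost is at most
$$(1+2\eta)(1+\eta)^2S_1\le(1+\omega)S_1\le\Lambda .$$
By Lemma 5, such a description exists with probability $2^{-\Omega(M)}$.

The same argument, with the evaluation rule for formulas, shows that $F$ has a formula of size at most $(1+\varepsilon)s'$ with probability $2^{-\Omega(M)}$. Since $M\ge\nu^2$ and $\nu\ge|\Psi|$ is large, the two probabilities sum to at most $2^{-|\Psi|}$. ∎

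### Proof of Theorem 2

Apply Lemma 3 with gap $5\gamma+1$, and take $\eta=1/2$. The reduction outputs $f$ and $s=\lfloor2S_0/\ell\rfloor$. If $\Psi$ is satisfiable, Lemma 7(a) gives the required OBDD.

Otherwise $\tau(H)>(5\gamma+1)k$, and (5) gives
$$\lambda(\tau(\Gamma)-4\delta M)\ge(5\gamma+\tfrac12)S_0 .$$
A fixed BP on one block defines a function $D$ on lists of ciphertexts: evaluate the BP on each of the corresponding records. If the BP agrees with $f$, then $D(C_t)=B_t$ for every $t$. By Lemma 4, this has probability at most $2^{1-(5\gamma+1/2)S_0}$.

By Lemma 8 with $X=2\gamma S_0$, a BP of size at most $\gamma s$ is determined by a string of at most $4\gamma S_0+o(M)\le5\gamma S_0$ bits. There are at most $2^{5\gamma S_0+1}$ such strings. Hence some BP of size at most $\gamma s$ agrees with $f$ with probability at most
$$2^{2-S_0/2}\le2^{-|\Psi|}.\qquad∎$$

## 8. What remains open

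The constant $\varepsilon$ in Theorem 1 is small, and we do not know whether the total problems are NP-hard to approximate within every constant. Our BP for $F$ reads its input a second time because of the test $x\in\{0,y_t\}$, so the total read-once problem is not covered. The proof also does not extend to MCSP, because the gates of a circuit cannot be assigned to blocks of variables as in Lemma 8.
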